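\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ub}{\mathbb U}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Rs}{\mathsf R}
\newcommand{\Js}{\mathsf J}
\newcommand{\Ds}{\mathsf D}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ml}{\mu^{\mathrm{loop}}}

\begin{document}

\title{The law of the loops that touch the boundary\\ of a Brownian loop-soup cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

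\begin{abstract}
We determine the conditional law of a planar Brownian loop-soup inside the outer boundary of a cluster, for every intensity $c\in(0,1]$, and the conditional law of a Brownian loop given its outer boundary. Each Fourier coefficient of each correlation measure of the boundary excursions is a finite explicit expression, obtained from the Virasoro algebra.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Main result and outline of the proof}

Fix $c\in(0,1]$, define $\kappa\in(8/3,4]$ by $c=(3\kappa-8)(6-\kappa)/(2\kappa)$, and put $\alpha=4/\kappa-1\in[0,1/2)$. Let $\Lambda$ be a soup of oriented Brownian loops with intensity $c$ in the unit disk $\Ub$. Let $O$ be the domain enclosed by the outer boundary of the outermost cluster that surrounds the origin, and map the loops contained in $\overline O$ conformally to $\overline\Ub$. Qian and Werner \cite{QW1} proved that the image is independent of $O$, and that it consists of a loop-soup and of an independent family $\Lambda^\partial$ of loops that touch the unit circle. Our aim is to find the law of $\Lambda^\partial$.

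Cut the loops of $\Lambda^\partial$ into their excursions away from the circle, and call $\Ec$ the resulting collection. Any $n$ distinct excursions $e_1,\ldots,e_n$ define a permutation $\sigma(e)$ of $\{1,\ldots,n\}$: it sends $i$ to $j$ if $e_j$ is the next one of these excursions along the loop that contains $e_i$. The excursions and these permutations describe the loops up to time-parametrization. We write $|\sigma|$ for the number of cycles of $\sigma$. We also set $\nu_{x,y}=|x-y|^{-2}P_{x,y}$, where $P_{x,y}$ is the law of the Brownian excursion from $x$ to $y$ in $\Ub$.

The answer involves polynomials in the coefficients of a conformal map. Write
\[
f(z)=a\varphi(z),\qquad \varphi(z)=z+b_1z^2+b_2z^3+\cdots,\qquad r=|a|^2 .
\]
Let $\Pc$ be the span of the functions $r^h(\log r)^jQ$ of $f$, where $h\in\Cb$, $j\ge0$, and $Q$ is a polynomial in the $b_k$ and $\bar b_k$. The value $P(\id)$ of $P\in\Pc$ at the identity map is obtained by setting $r=1$ and $b_k=0$. With $z^{[j]}=z^j$ for $j\ge0$ and $z^{[j]}=\bar z^{|j|}$ for $j<0$, define $B_{j,k}\in\Pc$ by
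\begin{equation}\label{B}
\log\left|\frac{1-f(z)\overline{f(w)}}{1-z\bar w}\right|^2-\log\left|\frac{f(z)-f(w)}{z-w}\right|^2=\sum_{j,k\in\mathbb Z}B_{j,k}\,z^{[j]}w^{[k]}.
\end{equation}
Thus $B_{0,0}=-\log r$, $B_{1,0}=-b_1$, $B_{1,-1}=1-r$ and $B_{1,1}=b_1^2-b_2$.

For $k\ge1$, let $\mathsf d_k$ be the derivation in the variables $b_l$ that sends $b_l$ to the coefficient of $z^{l+1}$ in $\varphi(z)^{k+1}$, and let $\bar{\mathsf d}_k$ be its complex conjugate. The Virasoro operators $L_n$ on $\Pc$ are defined by
\begin{equation}\label{T}
T(z)=\sum_{n\in\mathbb Z}\frac{L_n}{z^{n+2}}=\frac c{12}\{\varphi,z\}+\frac{\varphi'(z)^2}{\varphi(z)^2}\Bigl(r\partial_r+\sum_{k\ge1}\varphi(z)^{-k}\mathsf d_k+\sum_{k\ge1}r^k\varphi(z)^k\bar{\mathsf d}_k\Bigr),
\end{equation}
where $\{\varphi,z\}$ is the Schwarzian derivative. Their complex conjugates are denoted by $\bar L_n$. A \emph{word} is a finite, possibly empty, product of operators $L_{-n}$ and $\bar L_{-n}$ with $n\ge1$. Finally, consider the entire function
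\begin{equation}\label{chi}
\chi(h)=\frac{\cos\bigl(\pi\sqrt{\alpha^2+16h/\kappa}\,\bigr)}{\cos(\pi\alpha)} .
\end{equation}

\begin{proposition}\label{omega}
There is exactly one linear form $\omega$ on $\Pc$ such that:
\begin{enumerate}
\item[(a)] $\omega(Wr^h)=\chi(h)\,(Wr^h)(\id)$ for every word $W$ and every $h\in\Cb$;
\item[(b)] for every $P\in\Pc$, the function $h\mapsto\omega(r^hP)$ is entire, with derivative $\omega(r^hP\log r)$.
\end{enumerate}
If $Q$ is a polynomial in $r$, the $b_k$ and the $\bar b_k$, then $\omega(r^hQ)$ is a finite sum $\sum_kq_k(h,c)\chi(h+k)$, where the $q_k$ are rational functions obtained by inverting an explicit finite matrix.
\end{proposition}

For instance, $L_{-1}\bar L_{-1}r^h=4h^2|b_1|^2r^h+2hr^{h+1}$, so that
\begin{equation}\label{example}
\omega(r^h|b_1|^2)=\frac{\chi(h)-\chi(h+1)}{2h}.
\end{equation}
Here is our main result.

\begin{theorem}\label{main}
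For each $n\ge1$, there is a finite positive measure $m_n$ on $(\partial\Ub)^{2n}$ with Fourier coefficients
\begin{equation}\label{fourier}
\int\prod_{i=1}^ny_i^{-j_i}x_i^{-k_i}\;m_n(dy_1,dx_1;\ldots;dy_n,dx_n)=\omega\Bigl(\prod_{i=1}^nB_{j_i,k_i}\Bigr).
\end{equation}
For every permutation $\sigma$ and every measurable $F\ge0$,
\begin{multline}\label{moments}
\Eb\Bigl[\sum_{e_1,\ldots,e_n\in\Ec\ \mathrm{distinct}}F(e_1,\ldots,e_n)\,1_{\sigma(e)=\sigma}\Bigr]\\
=\Bigl(\frac c2\Bigr)^{|\sigma|}\int m_n(dy_1,dx_{\sigma(1)};\ldots;dy_n,dx_{\sigma(n)})\int F\,\prod_{i=1}^n\nu_{x_i,y_i}(de_i).
\end{multline}
These identities determine the law of $\Lambda^\partial$, and in particular the laws of $\Ec$ and of its trace.
\end{theorem}

The formula has a simple heuristic reading. If $f$ maps a domain $D\supset\Ub$ onto $\Ub$, then \eqref{B} is $2\pi$ times the difference between the Green's functions of $D$ and $\Ub$. So $\Ec$ looks like the family of excursions in $\Ub$ of a loop-soup in a larger domain $D$, averaged over $D$ by $\omega$. This average, which is not a probability measure, undoes the passage from $\Ub$ to $O$: by \cite{SSW}, the moment of order $-2h$ of the conformal radius of $O$ is $1/\chi(h)$ whenever it is finite.

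The proof interpolates between a plain loop-soup and the picture inside $O$. We use the boundary condition that appears when a cluster boundary has only been partly discovered, so that the excursions are attached to an arc of length $\theta\in(0,2\pi)$. In Section~\ref{S3}, we show that \eqref{moments} holds for some measures $m_n$, and for some measures $m^\theta_n$ in the case of an arc. In Section~\ref{S4}, we grow the arc along an SLE$_\kappa$ curve. This gives a finite linear system of differential equations in $\theta$ for the Fourier coefficients of $m_n^\theta$, with known behavior at $\theta=0$. In Section~\ref{S5}, we show that transport from $\theta=0$ to $\theta=2\pi$ commutes with the $L_n$, which reduces all these systems to one hypergeometric equation. Section~\ref{S6} treats the limit $c\to0$.

\subsection*{Consequences and earlier work}

For $c=1$, the unoriented excursions form a Poisson point process. Qian and Werner identified the trace in \cite{QW1}, using the Gaussian free field, and then the process itself in \cite{QW2}. In \cite{QW2} they also showed that, for every $c$, the excursions are independent Brownian excursions given their endpoints. They asked what the law is when $c<1$, and noted that it was unknown even for a single Brownian loop. Qian \cite{Q} proved a conformal restriction property for partly discovered boundaries, and Lehmkuehler, Qian and Werner \cite{LQW} described the case of several arcs for $c=1$.

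For $c<1$, the exact results on $\Ec$ that we know of concern the first moment. Jego, Lupu and Qian \cite{JLQ2} found the mean occupation density $5/\pi$ for a Brownian loop, and pointed out that its excursions are not Poissonian. Enguehard \cite{E} recently computed the intensity measure of $\Ec$ for all $c$, and records that the full distribution remains unknown. These formulas correspond to $n=1$ below. Our method also settles the case of one loop.

\begin{theorem}\label{loop}
Consider the Brownian loop measure, restricted to loops in $\Ub$ that surround the origin. Condition on the outer boundary of the loop, and map the enclosed domain conformally to $\Ub$. Then the conclusions of Proposition~\ref{omega} and Theorem~\ref{main} hold for the image loop and its excursions, with $c=0$ in \eqref{T}, with $\chi$ replaced by
\[
\chi_0(h)=\frac5{3\pi}\cos\Bigl(\pi\sqrt{\tfrac14+6h}\Bigr),
\]
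and with $(c/2)^{|\sigma|}$ replaced by $1_{|\sigma|=1}$.
\end{theorem}

Let us record some values. Put $\rho=c\tan(4\pi/\kappa)/(\pi(4-\kappa))$. By continuity, $\rho=1/4$ for $c=1$, and $\rho=5/(2\pi^2)$ for the Brownian loop, for which $c=0$ and $\kappa=8/3$.

\begin{corollary}\label{cor}
Let $c\in[0,1]$.
\begin{enumerate}
\item[(i)] The endpoints of the excursions have intensity $\rho\,|x-y|^{-2}$ with respect to arc length on $(\partial\Ub)^2$, as in \cite{E}.
\item[(ii)] Let $N_\eps$ be the number of excursions that reach $\eps\overline\Ub$. For $c>0$, as $\eps\to0$,
\[
\Eb[N_\eps(N_\eps-1)\cdots(N_\eps-n+1)]\sim\frac c2\Bigl(\frac c2+1\Bigr)\cdots\Bigl(\frac c2+n-1\Bigr)\frac{(-1)^n\chi^{(n)}(0)}{(2\log(1/\eps))^n}.
\]
For the Brownian loop, $\Eb[N_\eps(N_\eps-1)]/\Eb[N_\eps]^2\to6/5$.
\item[(iii)] Write the second factorial moment measure of $\Ec$ as $\int\nu_{x_1,y_1}\otimes\nu_{x_2,y_2}\,dg_2$. Then
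\[
\int\Re(x_1\bar y_1)\,dg_2=-4\pi^2\rho\,(1-c)\,\frac{\kappa}{\kappa+4}.
\]
Hence, for every $c<1$, the unoriented excursions are not a Poisson process, even if one allows the intensity to be a random multiple of the one in (i).
\end{enumerate}
\end{corollary}

Several of our tools have a long history. The action \eqref{T} goes back to Kirillov and Yuriev \cite{KY}. The Virasoro algebra is known to act on SLE martingales \cite{BB,FW,Ky}, and it has been used to compute moments of SLE loops \cite{CP,BJ,GQW}; see \cite{JSW,MW2} for recent exact results on CLE by related methods. In conformal field theory, carrying a degenerate field around a point multiplies each highest-weight module by a cosine \cite{V,DGOT}. This was our guide for Section~\ref{S5}, where the version that we need is proved directly.

\section{Preliminaries}\label{S2}

For the Brownian path measures below, we refer to \cite{LW}. Let $\mu^D(z,w)$ be the measure on Brownian paths from $z$ to $w$ in $D$, whose mass is the Green's function $G_D(z,w)$. We omit $D$ when $D=\Ub$, and our normalization is $G(0,z)=\pi^{-1}\log(1/|z|)$. The loop measure $\ml$ is obtained from $\int\mu(z,z)\,dz$ by dividing by the duration and forgetting the root. The loop-soup with intensity $c$ is the Poisson point process with intensity measure $(c/2)\ml$.

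Let $H(z,x)=(1-|z|^2)/|x-z|^2=\sum_jz^{[j]}x^{-j}$ be the Poisson kernel. We define $\nu_{x,x}$ as the limit of $\nu_{x,y}$ as $y\to x$. Choose $e$ according to $\nu_{x,y}$ and two times $s<t$ according to Lebesgue measure. By the Markov property, $e[s,t]$ is then distributed according to
\begin{equation}\label{piece}
\frac1{2\pi}\iint H(w,x)H(z,y)\,\mu(w,z)\,dw\,dz .
\end{equation}
The mass of \eqref{piece} is bounded uniformly in $x$ and $y$, because $H(\cdot,x)$ is bounded in $L^{3/2}$ and $G(w,\cdot)$ is bounded in $L^3$. The occupation density of $\nu_{x,y}$ at the origin is $1/(2\pi)$. Computing it from the first visit to $\eps\overline\Ub$ gives, for all $\eps\in(0,1)$,
\begin{equation}\label{hit}
\frac{1-\eps}{1+\eps}\le2\log(1/\eps)\,\nu_{x,y}(e\text{ hits }\eps\overline\Ub)\le\frac{1+\eps}{1-\eps}.
\end{equation}

\medbreak

A \emph{marking} of a family of loops is a choice of $n$ disjoint time-intervals $[s_i,t_i]$ on these loops. Markings are counted with the measure $\prod ds_i\,dt_i$. The $i$-th interval carries a \emph{piece} $\gamma_i$, which goes from a point $w_i$ to a point $z_i$. It is followed along its loop by a \emph{link} $\zeta_i$, which ends where the next piece $\gamma_{\sigma(i)}$ starts. We write $p_i=(z_i,w_{\sigma(i)})$ for the endpoints of $\zeta_i$, and $p_I=(p_i)_{i\in I}$. Mecke's formula and the Markov property give, for $\Psi\ge0$,
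\begin{equation}\label{mecke}
\Eb\int_{\substack{\text{markings with}\\ \text{permutation }\sigma}}\Psi(\Lambda,\gamma,\zeta)=\Bigl(\frac c2\Bigr)^{|\sigma|}\int\Eb[\Psi(\Lambda\cup\Gamma,\gamma,\zeta)]\prod_i\mu(w_i,z_i)(d\gamma_i)\,\mu(p_i)(d\zeta_i)\,dw_i\,dz_i ,
\end{equation}
where $\Gamma$ consists of the $|\sigma|$ loops formed by the pieces and links.

Consider a random family of loops, and a class of markings with permutation $\sigma$ whose pieces lie in a domain $U$. We say that this class has \emph{density} $R$ if the expected measure of $(\gamma_1,\ldots,\gamma_n)$ is
\[
(c/2)^{|\sigma|}\int R(p_1,\ldots,p_n)\prod_i\mu^U(w_i,z_i)\,dw_i\,dz_i .
\]
Densities are conformally invariant, since $ds_i\,dt_i$ and $dw_i\,dz_i$ are both multiplied by $|f'(w_i)f'(z_i)|^2$ under a conformal map $f$.

\medbreak

We use three known facts about loop-soup clusters.

\smallskip
(A) \cite{SW} The outer boundaries of the outermost clusters are Jordan curves $\partial O_j$, which form a CLE$_\kappa$. The sets $\overline O_j\subset\Ub$ are disjoint and contain all the loops. For each $\eps>0$, only finitely many of them have diameter larger than $\eps$.

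\smallskip
(B) \cite[Theorem 1]{QW1} Given the CLE, the families of loops in the sets $\overline O_j$ are independent. Each is the conformal image of one M\"obius invariant law on families of loops in $\overline\Ub$. We call this the \emph{wired law}.

\smallskip
(C) (Markov property of CLE explorations \cite{SW}; see also \cite{Q} and \cite[Section 2]{MW1}.) Let $B$ be the open disk of radius $3/4$ centered at $1$, and move along the real axis from $1$ to $1/2$. With positive probability one meets a CLE loop that is not contained in $B$. Let $o$ be the first point where this happens, and let $\beta$ be the arc of this loop traced counterclockwise from $o$ until it leaves $B$. Let $\xi$ consist of $o$, $\beta$ and the CLE loops that meet $(o,1]$. Remove from $\Ub$ the segment $[o,1]$, the arc $\beta$ and the closed interiors of those loops, and let $D$ be the remaining component that contains $0$. Given $\xi$, the rest of the loop is a chordal SLE$_\kappa$ in $D$ from the tip of $\beta$ to $o$. Given this curve as well, the CLE loops in the part of $D$ to its right form a CLE$_\kappa$.

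\smallskip
For a simply connected domain $D$ with two distinct prime ends $x$ and $x'$, we define the \emph{mixed law} as follows. Sample an SLE$_\kappa$ curve $\eta$ from $x$ to $x'$. Then sample independently a wired configuration on its left and a loop-soup on its right. The loops can only touch $\partial D$ on the closed counterclockwise arc from $x'$ to $x$, which we call the \emph{wired arc}.

The mixed law is conformally invariant. By the Markov property of SLE, conditioning on an initial part of $\eta$ gives the mixed law in the slit domain. By (B) and (C), the conditional law given $\xi$ of the loops of $\Lambda$ that meet $D$ is the mixed law.

\section{Harmonic functions and excursions}\label{S3}

A function of several points is called \emph{multi-harmonic} if it is harmonic in each of them. The goal of this section is to prove the next lemma and to deduce \eqref{moments}, for measures that remain to be identified.

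\begin{lemma}\label{density}
Consider the wired law or the mixed law in $D$. There exist non-negative multi-harmonic functions $s^D(p_1,\ldots,p_n)$ on $D^{2n}$, symmetric in the $p_i$ and equal to $1$ for $n=0$, such that for every $\sigma$:
\begin{enumerate}
\item[(i)] the markings with pieces in $D$, all of whose links touch $\partial D$, have density $s^D$;
\item[(ii)] the markings with pieces in $D$ have density
\[
S^D(p_1,\ldots,p_n)=\sum_{I\subset\{1,\ldots,n\}}s^D(p_I)\prod_{i\notin I}G_D(p_i).
\]
\end{enumerate}
\end{lemma}

We treat the two laws together. In the wired case, we put $\xi=\partial O$ and $D=O$. In the mixed case, $\xi$ and $D$ are as in (C), with $D=\emptyset$ if no suitable loop is met. Fix a countable family $\mathscr U$ of smooth Jordan domains, containing $0$ and relatively compact in $\Ub$, such that every simply connected subdomain of $\Ub$ that contains $0$ is an increasing union of members of $\mathscr U$ relatively compact in it.

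Take $U\in\mathscr U$ and $K=\overline U$. Let $\Lambda^K$ be the set of loops that avoid $K$, and let $A$ be the union of $K$ with all the other loops. Let $\xi_K$ be equal to $\xi$ if $K\subset D$, and to a cemetery point otherwise. The following locality property is a variant of the resampling argument in the last section of \cite{QW2}.

\begin{lemma}\label{local}
Almost surely, $\xi_K$ is equal to a measurable function of $(\Lambda^K,A)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ and $\Lambda'$ be two configurations that satisfy (A) and have the same data $(\Lambda^K,A)$. Suppose that $K\subset D$ for $\Lambda$. We show that they have the same $\xi$. Applying this to two loop-soups that are conditionally independent given their common data proves the lemma.

The data determine the clusters that avoid $K$, and the union of $K$ with the other clusters. Let $C$ be the union of $K$ and of those $\overline O_j$ that meet $K$. This set is compact, and we let $\hat C$ be its filling, that is, the complement of the unbounded component of $\Cb\setminus C$. The set $\hat C$ is also the filling of the closure of the union of $K$ and of the clusters whose filled closure meets $K$. So it is determined by the data.

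Each $\overline O_j$ is either contained in $\hat C$ or disjoint from it. Those of the second kind are the maximal sets among the filled closures of clusters that are disjoint from $\hat C$. They are therefore also determined by the data.

Next, a compact connected subset of $\partial\hat C\setminus K$ lies on a single curve $\partial O_j$, with $\overline O_j\subset\hat C$. Indeed, it is contained in $C$ and is at positive distance from $K$, so it is covered by finitely many of the disjoint closed sets $\overline O_j$ that meet $K$.

In the wired case, $\hat C=\overline O$. The last observation, applied to $\Lambda'$, shows that $\partial O$ is also one of its CLE loops.

In the mixed case, the segment $(o,1]$ avoids $C$, hence it avoids $\hat C$. So the two configurations have the same CLE loops meeting $(o,1]$. Let $\partial O_*$ be the CLE loop of $\Lambda$ that contains $\beta$. If $\overline O_*$ avoids $K$, then it is disjoint from $\hat C$, and it belongs to both configurations.

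Otherwise, $C$ coincides with $\overline O_*$ near $\beta$. By the Schoenflies theorem, $\beta$ has arbitrarily small neighborhoods whose part outside $\overline O_*$ is connected. This part meets $(o,1]$, so it avoids $\hat C$ when the neighborhood is small. Hence $\hat C$ coincides with $\overline O_*$ near $\beta$. It follows that $\beta$ is an arc of a CLE loop of $\Lambda'$, whose interior is on the same side of $\beta$. Thus $\Lambda'$ has the same $\xi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{density}]
Write $\xi_K=\Xi(\Lambda^K,A)$. For $I\subset\{1,\ldots,n\}$, consider the markings with permutation $\sigma$ and pieces in $U$ such that $\zeta_i$ leaves $U$ exactly when $i\in I$. We apply \eqref{mecke} to these markings, weighted by $y(\xi_K)$ for a bounded function $y\ge0$.

Adding $\Gamma$ to the soup does not change $\Lambda^K$, and it changes $A$ only through the parts of the links that lie outside $K$. A link that stays in $U$ therefore contributes a factor $G_U(p_i)$. A link that leaves $U$ can be cut at its first and last visits $u$ and $v$ to $\partial U$. These points are distributed according to the harmonic measures $\mathrm{hm}(z,du)$ and $\mathrm{hm}(w,dv)$ in $U$ seen from its two ends, and the middle part has measure $\mu(u,v)$. So the weighted markings have density $R^y(p_I)\prod_{i\notin I}G_U(p_i)$, where
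\[
R^y\bigl((z_i,w_i)_{i\le k}\bigr)=\int\Eb\Bigl[y\circ\Xi\Bigl(\Lambda^K,A\cup\bigcup_{i\le k}\zeta_i\Bigr)\Bigr]\prod_{i\le k}\mathrm{hm}(z_i,du_i)\,\mathrm{hm}(w_i,dv_i)\,\mu(u_i,v_i)(d\zeta_i).
\]

With all $z_i$ and $w_i$ at the origin, this integral defines a finite measure on triples $(\Xi,u,v)$. Its first marginal is absolutely continuous with respect to the law of $\xi_K$. Indeed, if $y(\xi_K)=0$ almost surely, then the weighted markings have zero expected measure, so $R^y=0$. Disintegrate this finite measure with respect to the law of $\xi_K$, and integrate the kernels $\mathrm{hm}(z_i,du_i)/\mathrm{hm}(0,du_i)$ and $\mathrm{hm}(w_i,dv_i)/\mathrm{hm}(0,dv_i)$ against the result. We obtain non-negative symmetric multi-harmonic functions $R_U$, depending on $\xi_K$, with $R^y=\Eb[y(\xi_K)R_U]$. Therefore, given $\xi$ and on $\{\overline U\subset D\}$, our markings have density
\[
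R_U(p_I)\prod_{i\notin I}G_U(p_i).
\]
This holds almost surely for all $U\in\mathscr U$, $\sigma$ and $I$ simultaneously.

Now fix $\xi$, and let $U$ increase to $D$ within $\mathscr U$. The class of markings whose links all leave $U$ decreases to the class in (i). So $R_U$ decreases to a limit $s^D$, which is multi-harmonic by Harnack's theorem and is the density in (i). The markings without condition on the links have density
\begin{equation}\label{sumI}
\sum_IR_U(p_I)\prod_{i\notin I}G_U(p_i)
\end{equation}
on $U^{2n}$. Letting $U$ increase to $D$ gives (ii). Finally, the conditional law given $\xi$ is the wired or mixed law in $D$. The lemma follows for all domains by conformal invariance.
\end{proof}

Since \eqref{sumI} equals $S^D$ for every $n$, induction on $n$ also gives
\begin{equation}\label{RU}
R_U(p_1,\ldots,p_n)=\sum_Is^D(p_I)\prod_{i\notin I}(G_D-G_U)(p_i).
\end{equation}
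This will be used in Section~\ref{S6}.

From now on, $s$ denotes the function $s^\Ub$ for the wired law. We write $s^\theta$ for the function of the mixed law in $\Ub$ with $x'=1$ and $x=e^{i\theta}$. The function $s$ is M\"obius invariant. Each $s^\theta$ is obtained from $s^\pi$ by a M\"obius map, so it depends smoothly on $\theta\in(0,2\pi)$. A non-negative multi-harmonic function on $\Ub^{2n}$ is the Poisson integral of a unique finite positive measure \cite[Chapter 2]{Ru}. We can therefore \emph{define} $m_n$ by
\begin{equation}\label{poisson}
(2\pi)^ns\bigl((z_i,w_i)_{i\le n}\bigr)=\int\prod_iH(z_i,y_i)H(w_i,x_i)\,m_n(dy_1,dx_1;\ldots;dy_n,dx_n),
\end{equation}
and $m_n^\theta$ in the same way from $s^\theta$. The Fourier coefficient in \eqref{fourier} is the coefficient of $\prod z_i^{[j_i]}w_i^{[k_i]}$ in \eqref{poisson}.

\begin{lemma}\label{exc}
Formula \eqref{moments} holds for the wired law with $m_n$, and for the mixed law with $m_n^\theta$. The total mass of $m_n^\theta$ is $O(\theta^{2n})$ as $\theta\to0$.
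\end{lemma}

\begin{proof}
Let $M$ and $M'$ be the measures on $n$-tuples of excursions defined by the two sides of \eqref{moments}. Let $M^\circ$ be the measure of $(e_i[s_i,t_i])_{i\le n}$ under $M\otimes\prod1_{s_i<t_i}ds_i\,dt_i$, and define $M'^\circ$ likewise. The links of a marking all touch the circle exactly when the pieces lie on distinct excursions. So Lemma~\ref{density}(i), \eqref{piece} and \eqref{poisson} show that $M^\circ=M'^\circ$. This measure is finite, so the excursions have finite durations $T_i$.

Erase the first $\eps$ units of time of the $i$-th piece, discarding the tuples for which it is too short. This maps $M^\circ$ onto the part of $M^\circ$ that comes from $\{s_i>\eps\}$, and similarly for $M'^\circ$. Subtracting, and repeating the operation at both ends of every piece, we see that the parts coming from
\[
\{s_i\le\eps\text{ and }t_i\ge T_i-\eps\text{ for all }i\}
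\]
agree. Integrate a bounded continuous $F\ge0$ that vanishes unless all $n$ paths hit a given compact subset of $\Ub$. Divide by $\eps^{2n}$ and let $\eps\to0$. By \eqref{hit}, $M'$ is finite on the tuples that hit any given compact subset. Fatou's lemma shows that the same is true of $M$. Dominated convergence then gives $M(F)=M'(F)$, so $M=M'$.

In particular, $m_n^\pi$ is carried by points of the closed upper half-circle. Map the arc from $1$ to $e^{i\theta}$ onto this half-circle by a M\"obius map that sends $0$ to the imaginary axis. The image $z_\theta$ of $0$ is at distance $O(\theta)$ from $-i$, so $H(z_\theta,\cdot)=O(\theta)$ uniformly on the upper half-circle. Hence $s^\theta(0,\ldots,0)=s^\pi(z_\theta,\ldots,z_\theta)=O(\theta^{2n})$.
\end{proof}

\section{One wired arc}\label{S4}

In this section we compute $m_n^\theta$. Let $D\ni0$ be simply connected, with marked prime ends $x$ and $x'$. Normalize the conformal map $f:D\to\Ub$ by $f(0)=0$ and $f(x')=1$, and write $f(x)=e^{i\theta}$. Define two derivations in the Taylor coefficients of $f$ and their conjugates by
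\[
\Rs_yf=\frac f2\,\frac{y+f}{y-f},\qquad\Rs_y\bar f=\frac{\bar f}2\,\frac{1+y\bar f}{1-y\bar f},\qquad\Js f=if,\qquad\Js\bar f=-i\bar f .
\]
In coordinates,
\[
\Rs_y=\tfrac12(a\partial_a+\bar a\partial_{\bar a})+\sum_{k\ge1}\bigl((a/y)^k\mathsf d_k+(\bar ay)^k\bar{\mathsf d}_k\bigr).
\]
Give degree $1$ to $a$, $\bar a$ and $\log r$, and degree $k$ to $b_k$ and $\bar b_k$. Let $V_N$ be the space of polynomials of degree at most $N$ in these variables. The finite-dimensional space $r^hV_N$ is stable under $\Rs_y$ and $\Js$. The space $\Pc$ is spanned by the elements of these spaces that are annihilated by $\Js$.

Run the SLE$_\kappa$ from $x$ to $x'$, parametrized by capacity seen from $0$. It is a radial SLE$_\kappa(\kappa-6)$ \cite{ScW}. The normalized maps $f_t$ of the slit domains $D_t$ and the angles $\theta_t$ thus satisfy
\[
d\theta_t=\sqrt\kappa\,d\mathrm B_t+\frac{\kappa-4}2\cot\frac{\theta_t}2\,dt,\qquad\partial_tf_t=f_t\,\frac{e^{i\theta_t}+f_t}{e^{i\theta_t}-f_t}+i\cot\frac{\theta_t}2\,f_t ,
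\]
where $\mathrm B$ is a standard Brownian motion. Let $Y:(0,2\pi)\to r^hV_N$ be smooth. By It\^o's formula, $Y(\theta_t)(f_t)$ is a local martingale for every initial configuration if and only if
\begin{equation}\label{ode}
\frac\kappa2Y''+\frac{\kappa-4}2\cot\frac\theta2\,Y'+\Bigl(2\Rs_{e^{i\theta}}+\cot\frac\theta2\,\Js\Bigr)Y=0 .
\end{equation}
Here we use that the first $N+1$ coefficients of the admissible maps $f$ fill a set with non-empty interior.

\begin{lemma}\label{solve}
Let $P\in r^hV_N$ with $\Js P=0$. Equation \eqref{ode} has a unique solution $Y_P$ with $Y_P=P+O(\theta^2)$ as $\theta\to0$, and this solution satisfies $Y_P'=O(\theta)$. As $\theta\to2\pi$, it converges to a limit $\Ds P$, and $(2\pi-\theta)Y_P'\to0$. Moreover, $u\mapsto\Ds(r^uP)(\id)$ is entire, with derivative $\Ds(r^uP\log r)(\id)$.
\end{lemma}

\begin{proof}
With $w(\theta)=\sin^{-2\alpha}(\theta/2)$, the equation reads $(wY')'=-wA_\theta Y$. Here $\|A_\theta\|\le C/\sin(\theta/2)$, and $A_\theta P$ is bounded because $\Js P=0$. Recall that $2\alpha<1$. If $Y=P+O(\theta^2)$ is a solution, then $A_\theta Y$ is bounded near $0$, so $wY'$ has a limit at $0$. A non-zero limit would make $Y-P$ of order $\theta^{1+2\alpha}$, which is excluded. The solutions in question are therefore those of
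\[
Y(\theta)=P-\int_0^\theta\frac{dt}{w(t)}\int_0^tw(v)A_vY(v)\,dv .
\]
For small $\eps$, the right-hand side is a contraction for the distance $\sup_{\theta\le\eps}\theta^{-2}|Y_1-Y_2|$ on the functions of the form $P+O(\theta^2)$. This gives existence, uniqueness and $Y'=O(\theta)$.

Near $2\pi$, use the variable $t=2\pi-\theta\in(0,1]$. One integration gives
\[
|Y'(t)|\le Ct^{2\alpha}\Bigl(1+\int_t^1v^{-1-2\alpha}|Y(v)|\,dv\Bigr)\le C'\log(2/t)\Bigl(1+\sup_{[t,1]}|Y|\Bigr).
\]
By Gronwall's lemma, $Y$ is bounded, and $Y'=O(\log(2/t))$. This proves the claims at $2\pi$.

Finally, $r^{-u}A_\theta r^u=A_\theta+4u/\kappa$, and all our estimates are locally uniform in $u$. So $r^{-u}Y_{r^uP}$ is entire in $u$, up to and including $\theta=2\pi$. By uniqueness, $\partial_uY_{r^uP}=Y_{r^uP\log r}$.
\end{proof}

We extend $P\mapsto Y_P$ and $\Ds$ to $\Pc$ by linearity.

\begin{lemma}\label{arc}
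Let $P=\prod_{i\le n}B_{j_i,k_i}$. The Fourier coefficient of $m_n^\theta$ with indices $(j_i,k_i)_{i\le n}$ is $Y_P(\theta)(\id)$.
\end{lemma}

\begin{proof}
Consider the mixed law in $(D,x,x')$, and a small disk $U$ around $0$ with $\overline U\subset D\cap\Ub$. Let $\phi$ be bounded with compact support in $U^{2n}$. Let $X$ be the integral of
\[
(2/c)^n\,\phi\bigl((z_i,w_i)_{i\le n}\bigr)\Big/\prod_iG_U(w_i,z_i)
\]
over the markings with pieces in $U$ whose permutation is the identity. By Lemma~\ref{density}(ii), $X$ is integrable. As long as $\eta$ has not reached $\overline U$, the same lemma in $D_t$ gives
\begin{equation}\label{mart}
\Eb[X\mid\eta[0,t]]=\int\phi\,S^{D_t}.
\end{equation}
So the right-hand side, stopped before $\eta$ reaches $\overline U$, is a martingale.

The same then holds with $S^D$ replaced by
\[
\Sigma^D=(2\pi)^n\sum_IS^D(p_I)\prod_{i\notin I}\bigl(-G(p_i)\bigr)=(2\pi)^n\sum_Is^\theta(f(p_I))\prod_{i\notin I}(G_D-G)(p_i),
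\]
because $G$ is deterministic and integrable. The function $\Sigma^D$ is multi-harmonic in $U^{2n}$. Its coefficient of $\prod z_i^{[j_i]}w_i^{[k_i]}$ is therefore of the form $\int\phi\,\Sigma^D$, and is a martingale too.

Since $2\pi(G_D-G)$ is the left-hand side of \eqref{B}, this coefficient has the form $Y(\theta)(f)$, where $Y$ is a smooth function with values in some $V_N$. Hence $Y$ solves \eqref{ode}. The term $I=\emptyset$ contributes $P$. Each other term is linear in finitely many Fourier coefficients of $m^\theta_{|I|}$, and is $O(\theta^2)$ by Lemma~\ref{exc}. So $Y=Y_P$. At $f=\id$, only the term $I=\{1,\ldots,n\}$ remains, which proves the lemma.
\end{proof}

\section{Closing the arc}\label{S5}

We now compute $\Ds$, and then let $\theta$ tend to $2\pi$.

\begin{lemma}\label{eigen}
For every word $W$ and every $h\in\Cb$, one has $\Ds(Wr^h)=\chi(h)\,Wr^h$.
\end{lemma}

\begin{proof}
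\emph{The empty word.} We have $\Rs_yr^h=hr^h$, so \eqref{ode} is a scalar equation for $P=r^h$. In the variable $v=\sin^2(\theta/4)$, it is the hypergeometric equation
\[
v(1-v)\partial_v^2Y+(\tfrac12-\alpha)(1-2v)\partial_vY+(16h/\kappa)Y=0 .
\]
With $q^2=\alpha^2+16h/\kappa$, we get $Y_P=r^h\,{}_2F_1(q-\alpha,-q-\alpha;\frac12-\alpha;v)$. By Gauss's formula, the value of this hypergeometric function at $v=1$ is
\[
\frac{\Gamma(\frac12-\alpha)\Gamma(\frac12+\alpha)}{\Gamma(\frac12-q)\Gamma(\frac12+q)}=\chi(h).
\]

By induction on the length of $W$, it is now enough to prove that
\begin{equation}\label{commute}
\Ds L_nP=L_n\Ds P\qquad\text{whenever }P\in\Pc\text{ and }\Ds P\in\Pc .
\end{equation}
The statement for $\bar L_n$ follows, since complex conjugation preserves \eqref{ode}.

\medbreak
\emph{An operator that preserves solutions.} This step is easiest in the upper half-plane. Let $g$ be a conformal map from $D$ onto it, and denote the images of the marked points again by $x,x'\in\mathbb R$. We view $Y(\theta)(f)$ as a M\"obius invariant function of $x$, $x'$ and finitely many Taylor coefficients of $g$ at $0$. Put
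\[
\Delta=\frac{6-\kappa}{2\kappa},\qquad Z=|x-x'|^{-2\Delta}\,Y .
\]
For a rational function $v(u)$, let $\Vc_v$ be the sum of $v(x')\partial_{x'}+\Delta v'(x')$ and of the derivation that sends $g$ to $v(g)$ and $\bar g$ to $v(\bar g)$. Then $[\Vc_v,\Vc_w]=\Vc_{vw'-wv'}$.

In these coordinates, the curve is a chordal SLE$_\kappa(\kappa-6)$ \cite{ScW}. So $Y$ is a local martingale, that is, \eqref{ode} holds, if and only if $\Ac Z=0$, where
\[
\Ac=\frac\kappa2\partial_x^2+2\Vc_{1/(u-x)} .
\]
For $t=y-x$ and small $z\ne0$, define
\[
\Sc_y=\Vc_{1/(y-u)}+\frac1t\partial_x+\frac\Delta{t^2},\qquad\mathcal T(z)=\frac c{12}\{g,z\}+g'(z)^2\Sc_{g(z)} .
\]
Write $y=g(z)$. The derivation in $\Ac$ sends $y$ to $2/t$, $g'(z)^2$ to $-4g'(z)^2/t^2$, and $\{g,z\}$ to $-12g'(z)^2/t^4$. Therefore
\begin{equation}\label{bracket}
[\Ac,\mathcal T(z)]=g'(z)^2\Bigl([\Ac,\Sc_y]+\frac2t\,\partial_y\Sc_y-\frac4{t^2}\Sc_y-\frac c{t^4}\Bigr),
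\end{equation}
where $y$ is held fixed in $[\Ac,\Sc_y]$. Direct computation gives
\begin{align*}
[\Ac,\Sc_y]&=\frac\kappa{t^2}\partial_x^2+\frac{\kappa(1+2\Delta)}{t^3}\partial_x+\frac{3\kappa\Delta}{t^4}+\Vc_{v_1},&v_1&=\frac{2t}{(u-x)^2(y-u)^2}-\frac2{t(u-x)^2},\\
\frac2t\,\partial_y\Sc_y-\frac4{t^2}\Sc_y&=-\frac6{t^3}\partial_x-\frac{8\Delta}{t^4}+\Vc_{v_2},&v_2&=-\frac2{t(y-u)^2}-\frac4{t^2(y-u)} .
\end{align*}
By partial fractions, $v_1+v_2=4/(t^2(u-x))$. Moreover $\kappa(1+2\Delta)=6$ and $(3\kappa-8)\Delta=c$. So \eqref{bracket} equals $2g'(z)^2t^{-2}\Ac$. In particular, $\Ac Z=0$ implies $\Ac\mathcal T(z)Z=0$.

\medbreak
\emph{Back to the disk.} In terms of $Y$, the operator $\Sc_y$ is the derivation that moves $g,\bar g,x,x'$ along the vector field $1/(y-u)$, plus multiplication by
\[
\Delta\,\frac{(x-x')^2}{(y-x)^2(y-x')^2}.
\]
Since $Y$ is M\"obius invariant, this vector field only matters up to polynomials of degree at most two. The M\"obius map that takes $g$ to $f$ takes $\bar g$ to $1/\bar f$, and does not change the Schwarzian derivative. Up to such polynomials, it takes the vector field $g'(z)^2/(g(z)-u)$ to
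\[
\frac{f'(z)^2}{f(z)^2}\cdot\frac u2\,\frac{y+u}{y-u},\qquad\text{where now }y=f(z).
\]
The vector field $\frac u2\frac{y+u}{y-u}$ acts on $f$ and $\bar f$ by $\Rs_y$, and it moves $e^{i\theta}$ with angular speed $k(\theta)=(y+e^{i\theta})/(2i(y-e^{i\theta}))$. We also have to rotate the picture in order to keep $f(x')=1$. We conclude that if $Y$ solves \eqref{ode}, then so does each Laurent coefficient in $z$ of
\begin{equation}\label{Ttilde}
\begin{split}
&\frac c{12}\{f,z\}Y+\frac{f'(z)^2}{f(z)^2}\,\Rs_yY\\
&\qquad+\frac{f'(z)^2}{f(z)^2}\Bigl(\bigl(k(\theta)-k(0)\bigr)Y'-k(0)\Js Y+\frac{\Delta y^2(e^{i\theta}-1)^2}{(y-e^{i\theta})^2(y-1)^2}\,Y\Bigr).
\end{split}
\end{equation}
If $Y$ takes values in $r^hV_N$, each of these coefficients takes values in some $r^hV_{N'}$. The first line of \eqref{Ttilde} is an operator that does not depend on $\theta$, applied to $Y$. On $\Pc$, this operator is $T(z)$.

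Take $Y=Y_P$. The coefficients of $k(\theta)-k(0)$ are $O(\sin(\theta/2))$. By Lemma~\ref{solve} and $\Js P=0$, each coefficient of the second line is $O(\theta^2)$ as $\theta\to0$. By uniqueness, the coefficient of $z^{-n-2}$ in \eqref{Ttilde} is therefore $Y_{L_nP}$. As $\theta\to2\pi$, each coefficient of the second line tends to $0$, by Lemma~\ref{solve} and $\Js\Ds P=0$. This proves \eqref{commute}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{omega}]
By Lemmas~\ref{solve} and~\ref{eigen}, the form $\omega(P)=(\Ds P)(\id)$ satisfies (a) and (b). It remains to show that (a) and (b) force the announced expression.

Give bidegrees $(1,1)$, $(k,0)$ and $(0,k)$ to $r$, $b_k$ and $\bar b_k$ respectively. By \eqref{T}, the operator $r^{-h}L_{-n}r^h$ raises the bidegree of a polynomial by $(n,0)$. It equals $L_{-n}+h\pi_n$, where $\pi_n$ is the coefficient of $z^n$ in $(z\varphi'/\varphi)^2$. Note that $\pi_n$ is $2nb_n$ plus a polynomial in $b_1,\ldots,b_{n-1}$.

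Fix $(l,l')$. Consider the triples $(k,\lambda,\lambda')$, where $k\ge0$ and $\lambda,\lambda'$ are partitions of $l-k$ and $l'-k$. The polynomials $r^k\prod\pi_{\lambda_i}\prod\bar\pi_{\lambda'_j}$ form a basis of the polynomials of bidegree $(l,l')$. They are also the leading coefficients in $h$ of
\[
r^{-h}\prod_iL_{-\lambda_i}\prod_j\bar L_{-\lambda'_j}\,r^{h+k}.
\]
The determinant of this last family is therefore a polynomial in $(h,c)$ whose leading coefficient in $h$ is a non-zero constant. So for all but finitely many $h$, this family is a basis, and the coordinates of any $Q$ in it are rational in $(h,c)$. Property (a) then gives $\omega(r^hQ)=\sum_kq_k(h,c)\chi(h+k)$. Property (b) determines $\omega$ at the remaining values of $h$, and on the terms that involve $\log r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Formula \eqref{moments} was proved in Lemma~\ref{exc}. By Lemmas~\ref{solve} and~\ref{arc}, the Fourier coefficients of the positive measures $m_n^\theta$ converge to the right-hand side of \eqref{fourier} as $\theta\to2\pi$. So these measures converge weakly, and $s^\theta$ converges locally uniformly to a multi-harmonic function $\tilde s$. To prove \eqref{fourier}, we have to check that $\tilde s=s$.

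Consider the mixed law in $\Ub$ with $\theta=\pi$, and let $O'$ be the domain to the left of $\eta$. For a small disk $U$ around $0$, the event $\overline U\subset O'$ has positive probability. On this event, let $t$ tend to the time at which $\eta$ reaches its target. Then $D_t$ converges to $O'$ in the Carath\'eodory sense, seen from $0$. Also $\theta_t\to2\pi$, because a Brownian motion from $0$ has to cross the remaining part of $\eta$ in order to reach the part of $\partial D_t$ that is not wired. Along a subsequence, $f_t$ converges to a conformal map $f$ from $O'$ onto $\Ub$.

By martingale convergence, the left-hand side of \eqref{mart} tends to $\Eb[X\mid\eta]$, which is given by Lemma~\ref{density}(ii) for the wired law in $O'$. Using countably many test functions $\phi$, we get
\[
\sum_I\tilde s(f(p_I))\prod_{i\notin I}G_{O'}(p_i)=\sum_Is(f(p_I))\prod_{i\notin I}G_{O'}(p_i)
\]
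almost everywhere on $U^{2n}$, for every $n$. By induction on $n$, the functions $\tilde s$ and $s$ agree near the origin, hence everywhere.

Let us finally check that the law is determined. The mass of $m_n$ is
\[
\omega((-\log r)^n)=(-1)^n\chi^{(n)}(0).
\]
Since $|\chi(h)|\le Ce^{C\sqrt{|h|}}$, Cauchy's estimate on the circle $|h|=n^2$ gives $n!\,|\chi^{(n)}(0)|\le C^n$ for some other constant $C$. By \eqref{moments} and \eqref{hit}, for each $\eps\in(0,1)$, the $n$-th factorial moment of $N_\eps$ is thus at most $C_\eps^n$.

Consequently, the inclusion-exclusion series for the joint law of the $N_\eps$ excursions that reach $\eps\overline\Ub$ and of their permutation converges absolutely. All its terms are given by \eqref{moments}. Letting $\eps\to1$, we obtain the law of all the excursions together with their cyclic orders along the loops. A Brownian loop does not stay on a Jordan curve during any time-interval, so the excursions occupy a dense set of times. They therefore determine the loops up to parametrization.
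\end{proof}

\section{One Brownian loop}\label{S6}

We now prove Theorem~\ref{loop} by letting $c\to0$. We indicate the dependence on $c$ by a subscript.

\subsection*{The limit of the formula}

We have $c=(1-2\alpha)(1+3\alpha)/(1+\alpha)$, so $(c/2)\chi_c\to\chi_0$ locally uniformly. The determinants in the proof of Proposition~\ref{omega} do not vanish identically in $h$ when $c=0$. Hence $(c/2)\omega_c(r^hQ)$ converges uniformly on every sufficiently large circle $|h|=R$. By the maximum principle, it converges locally uniformly in $\Cb$. The limit defines a form $\omega_0$ that satisfies (a) and (b) for $c=0$ and $\chi_0$. Uniqueness follows as before.

Thus for $n\ge1$, the measures $(c/2)m_{n,c}$ converge weakly to the positive measure with Fourier coefficients $\omega_0(\prod B_{j_i,k_i})$. The functions $(c/2)s_c$ converge locally uniformly to the corresponding M\"obius invariant function $s_0$, with $s_0=0$ for $n=0$.

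\subsection*{The limit of the cluster}

We first note that for each $\delta>0$,
\begin{equation}\label{small}
\Pb(\Lambda_c\text{ has a cluster of diameter larger than }\delta)\le C_\delta\,c .
\end{equation}
Indeed, the probability that a cluster of $\Lambda_1$ crosses an annulus tends to $0$ with the inner radius \cite{JLQ1}. So $\overline\Ub$ can be covered by finitely many disks, each of which avoids all clusters of diameter larger than $\delta$ with positive probability. By the FKG inequality, $\Lambda_1$ has no such cluster with positive probability. Since $\Lambda_1$ contains $\lfloor1/c\rfloor$ independent copies of $\Lambda_c$, this gives \eqref{small}.

The outer boundary of a Brownian loop $\ell$ is a Jordan curve \cite{W}. Let $O(\ell)$ be its interior. Fix $U\in\mathscr U$, and equip the set of simply connected domains $D$ with $\overline U\subset D\subset\Ub$ with the Carath\'eodory topology seen from $0$. Let $\Phi$ be continuous with compact support in this set, and put $\Phi(D)=0$ for all other domains.

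Suppose that $\ell$ surrounds $0$ and that all clusters of $\Lambda_c$ have diameter at most $\delta$, with $\delta$ small. Then the domain $O(\Lambda_c\cup\{\ell\})$ contains $O(\ell)$, and is contained in the filling of the $\delta$-neighborhood of $\ell$. If instead $0\notin\overline{O(\ell)}$, this domain has diameter at most $\delta$ for small $\delta$. So \eqref{small} shows that for almost every $\ell$,
\begin{equation}\label{oneloop}
\Eb[\Phi(O(\Lambda_c\cup\{\ell\}))]\to\Phi(O(\ell)).
\end{equation}

We claim that
\begin{equation}\label{vague}
(2/c)\,\Eb[\Phi(O_c)]\to\ml[\Phi(O(\ell))].
\end{equation}
Choose $\delta$ with $\delta\overline\Ub\subset U$, and let $N$ be the number of loops of diameter larger than $\delta/10$. This is a Poisson variable with mean $O(c)$, so $\Eb[N1_{N\ge2}]=O(c^2)$. If $N=0$ and $\overline U\subset O_c$, then each of the strips $\{-\delta<\Re z<0\}$ and $\{0<\Re z<\delta\}$ contains a chain of loops of diameter larger than $\delta/2$. The events for the two strips are independent, so by \eqref{small} this has probability $O(c^2)$. Hence $\Eb[\Phi(O_c)]=\Eb[N\Phi(O_c)]+O(c^2)$. Mecke's formula and \eqref{oneloop} give \eqref{vague}.

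\subsection*{Conclusion of the proof}

Let $\sigma$ be an $n$-cycle. Let $X(\ell)$ be the integral of a bounded function $F(\gamma_1,\ldots,\gamma_n)$ over the markings of $\ell$ with permutation $\sigma$, whose pieces lie in $U$ and whose links all leave $U$. This function is $\ml$-integrable. By Mecke's formula and \eqref{oneloop},
\[
(2/c)\,\Eb\Bigl[\Phi(O_c)\sum_{\ell\in\Lambda_c}X(\ell)\Bigr]\to\ml[\Phi(O(\ell))X(\ell)].
\]
By \eqref{RU}, the left-hand side equals $(2/c)\Eb[\Phi(O_c)x_c(O_c)]$, where
\[
x_c(D)=\int F\,\sum_I\frac c2\,s_c^D(p_I)\prod_{i\notin I}(G_D-G_U)(p_i)\prod_i\mu^U(w_i,z_i)(d\gamma_i)\,dw_i\,dz_i .
\]
On the support of $\Phi$, the function $x_c$ converges uniformly to the continuous function $x_0$ obtained by replacing $(c/2)s_c$ with $s_0$. By \eqref{vague},
\[
\ml[\Phi(O(\ell))X(\ell)]=\ml[\Phi(O(\ell))\,x_0(O(\ell))].
\]
So the conditional expectation of $X$ given $O(\ell)=D$ is $x_0(D)$, on $\{\overline U\subset D\}$.

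Let $U$ increase to $D$. We obtain Lemma~\ref{density}(i) for the Brownian loop, with $s_0$ in place of $(c/2)s_c$. The proof of \eqref{moments} in Lemma~\ref{exc} and the last part of the proof of Theorem~\ref{main} now apply without change. Permutations with several cycles do not occur, since there is only one loop. This proves Theorem~\ref{loop}.

\section{Some comments on the formula}\label{S7}

Let us first derive the values stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $c>0$. For $n=1$, the harmonic function $s(0,\cdot)$ is rotation invariant, hence constant. By M\"obius invariance, $s$ is constant, so $m_1$ is uniform. Its mass is $-\chi'(0)$, and \eqref{chi} gives
\[
-\frac c2\,\chi'(0)=4\pi^2\rho,\qquad\chi(1)=\chi(0)=1,\qquad\chi'(1)=\frac\alpha{2+\alpha}\,\chi'(0).
\]
This proves (i). The first part of (ii) follows from \eqref{hit}, from the mass of $m_n$, and from the identity $\sum_\sigma t^{|\sigma|}=t(t+1)\cdots(t+n-1)$.

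For (iii), we add the contributions of the two permutations and use \eqref{example}:
\[
\int x_1\bar y_1\,dg_2=\frac{c^2}4\,\omega\bigl((r-1)\log r\bigr)+\frac c2\,\omega(|b_1|^2)=\frac{c(1-c)}4\bigl(\chi'(0)-\chi'(1)\bigr).
\]
This is the announced value. The function $\Re(x_1\bar y_1)$ does not depend on the orientations. For a Poisson process whose intensity is a random multiple of the one in (i), its integral would be zero.

For the Brownian loop, (i) and (iii) follow by letting $c\to0$. The ratio in (ii) tends to $\chi_0''(0)/\chi_0'(0)^2=120/100$.
\end{proof}

The Poisson description for $c=1$ was not used in the proof, so it provides a check. It says that the sum of the three measures obtained from $m_2$ by pairing four points in all possible ways is uniform. Corollary~\ref{cor}(iii) is one instance of this. For another, note that
\[
L_{-2}\bar L_{-2}1=\frac{c^2}4|B_{1,1}|^2+\frac c2r^2,\qquad\text{so that}\qquad\omega(|B_{1,1}|^2)=\frac2c\bigl(1-\chi(2)\bigr).
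\]
On the other hand, $\omega(B_{1,-1}^2)=\chi(2)-1$. The Fourier coefficient $2\omega(B_{1,-1}^2)+\omega(|B_{1,1}|^2)$ of the sum thus vanishes when $c=1$, as it should. The measure $m_2$ itself is not uniform in that case, since $\chi(2)=\cos(2\pi\sqrt2)\ne1$. So even for $c=1$, Theorem~\ref{main} contains more than the Poisson description: it also says how the excursions are arranged into loops.

Lemmas~\ref{exc} and~\ref{arc} give the corresponding formula for a partly discovered boundary, in the setting of \cite{Q}. There, $\omega(P)$ is replaced by $Y_P(\theta)(\id)$. By the proof of Lemma~\ref{eigen}, this is obtained from one hypergeometric function by applying the coefficients of \eqref{Ttilde} and their conjugates, and by differentiating in $h$.

Finally, our description goes through correlation measures, and it does not provide a direct way to sample $\Ec$ when $c<1$. We have also not treated the Brownian excursion conditioned on its right boundary, which is the other example raised in \cite{QW2}. It would require additional marked points in \eqref{ode}.

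\end{document}
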